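# Polynomially bounded cohomology, Euclidean filling and embeddings of discrete groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We embed an arbitrary finitely generated group, without distortion, in a group which satisfies the Euclidean isoperimetric inequality for cycles of every dimension, and whose polynomially bounded cohomology equals its ordinary cohomology for all coefficients. If the given group is finitely presented, the larger group is of type $F_\infty$.

**Contents**

Introduction
1. Construction of the overgroup
 - 1.1. Null systems in the infinite symmetric group
 - 1.2. The group $\Gamma$
2. Higher Dehn functions
 - 2.1. Chains of bounded mesh
 - 2.2. Compressing a cycle
 - 2.3. Filling a compressed cycle
 - 2.4. The Euclidean inequality
 - 2.5. Cohomology and other consequences

Appendix. Subdivision of cycles at all scales

## Introduction

The cohomology of a finitely generated group $\Gamma$ with coefficients in a module $A$ is computed by the equivariant functions $\Gamma^{n+1}\to A$. Call a $\mathbb Q[\Gamma]$-module $A$ *semi-normed* if it carries a family of semi-norms, in each of which every orbit map $g\mapsto ga$ grows at most polynomially in the word-length $|g|$. The cochains of polynomial growth in each semi-norm form a subcomplex, and its inclusion induces a map
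$$\eta^*:PH^*(\Gamma;A)\to H^*(\Gamma;A).$$
Surjectivity of $\eta^*$ for trivial coefficients is one of the two hypotheses from which Connes and Moscovici derived the Novikov conjecture [CM]. The group is *strongly isocohomological* if $\eta^*$ is an isomorphism for all $A$.

This property is governed by isoperimetric inequalities. Suppose $\Gamma$ is of type $FP_\infty$. Let $P_*$ be a resolution of $\mathbb Z$ by finitely generated free $\mathbb Z[\Gamma]$-modules, equipped with their $\ell^1$-norms. For $n\ge1$ and an $n$-cycle $z$ put
$$\operatorname{Fill}(z)=\min\{\|w\| : \partial w=z\},\qquad FV^{n+1}_\Gamma(v)=\sup\{\operatorname{Fill}(z):\|z\|\le v\}.$$
For groups of type $F_\infty$ one also has the Dehn functions $\delta^n_\Gamma$, defined by filling $n$-spheres with balls. The classical Dehn function is $\delta^1_\Gamma$.

Ogle [O] showed that polynomial filling in all dimensions makes $\eta^*$ an isomorphism, and applied this to combable and nilpotent groups (see also [Me]). Ji and Ramsey proved a converse [JR]. Recent sources of examples are [SW] and [Wei]. Ogle asked whether a polynomial bound on the first Dehn function propagates to all dimensions [O, Question 2.2.5], and it does not [JOR].

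One may then ask whether such bounds can be achieved by enlarging the group. For $\delta^1$ there is an obstruction, and it is completely understood: a finitely generated group embeds in a finitely presented group with polynomial Dehn function exactly when its word problem is in NP [BORS]. We show that for all the other filling functions there is no obstruction, even to having the exponents of Euclidean space in all dimensions at once.

**Theorem A.** *Every finitely generated group $G$ is a subgroup of a group $\Gamma$ of type $FP_\infty$ with the following properties.*

*i) For every $n\ge1$ there is a constant $\kappa_n$ with $FV^{n+1}_\Gamma(v)\le\kappa_n v^{(n+1)/n}$.*

*ii) The inclusion is isometric for a given word metric on $G$ and a suitable word metric on $\Gamma$.*

*iii) If $G$ is finitely presented, then $\Gamma$ is of type $F_\infty$ and $\delta^n_\Gamma(v)\preceq v^{(n+1)/n}$ for all $n\ge2$.*

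None of the exponents in i) can be lowered (Remark 2.5.1).

**Theorem B.** *The group $\Gamma$ of Theorem A is strongly isocohomological. If $A$ is a normed module with isometric action, every class in $H^n(\Gamma;A)$ is represented by a cocycle of polynomial growth of degree at most $n$.*

**Corollary C.** *There is a single strongly isocohomological group of type $F_\infty$, satisfying the inequalities of Theorem A, which contains every finitely generated recursively presented group.*

This group has unsolvable word problem. So the restriction $n\ge2$ in iii) is necessary, and the implication in [O, Theorem B] cannot be reversed even if $\eta^*$ is bijective in every degree. Engel asked whether the homological and homotopical notions of polynomial contractibility agree for groups of type $F_\infty$ [E, §1.2, Question 1]. The same group shows that they do not.

The closest earlier results concern finiteness properties. After the embedding theorems of Higman [H] and Leary [L], Bartholdi and Mikhailov embedded every countable group in a group of type $FP_n$, for each finite $n$ [BM]. A group of type $F_\infty$ containing all finitely presented groups was constructed in [OA]. On the quantitative side, Brady, Kropholler and Soroko found groups of type $FP_2$ with quartic $FV^2$ and unsolvable word problem [BKS]. The proof of Theorem A uses none of these results.

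In section 1 we construct $\Gamma$ as an ascending HNN extension. Its defining endomorphism is conjugate to its own square, and it belongs to a system of diagonal relations that annihilates it additively. Killing homology by diagonal homomorphisms is familiar from [BDH]. Combining a system of such relations with an ascending HNN extension is, as we understand it, the qualitative scheme of [OA], and we claim no novelty for it. Our system comes from an argument of Kochen–Specker type [KS] over finite fields.

Section 2 contains the estimates. An endomorphism conjugate to its square gives rise to an action of Thompson's group $F$, as Freyd and Heller observed [FH]. In section 2.2 we combine this with Guba's quadratic isoperimetric inequality for $F$ to move a cycle into the base group, at a cost of volume times diameter. In section 2.3 the diagonal relations fill the resulting cycle up to error terms. In section 2.4 the errors are absorbed by an induction on volume, using the cutting argument of Gromov [Gr] and Wenger [Wen].

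That induction needs a subdivision of cycles at all scales, in the spirit of [Y2] and [BWY], but with no bound on the dimension of the ambient space. We construct it in the appendix from the random clustering of [MPVX].

A remark on notation: $\mathbb N$ contains $0$, chains have integer coefficients, and $f^2$ means $f\circ f$.

## 1. Construction of the overgroup

### 1.1 Null systems in the infinite symmetric group

**Definition 1.1.1.** Let $f:\Lambda\to\Lambda'$ be a group homomorphism. A *null system* for $f$ consists of homomorphisms $\phi_0=f,\phi_1,\dots,\phi_m:\Lambda\to\Lambda'$ and a set $\mathcal T$ of triples of indices such that

i) for $(i,j,k)\in\mathcal T$, the images of $\phi_j$ and $\phi_k$ commute and $\phi_i(u)=\phi_j(u)\phi_k(u)$ for all $u$;

ii) in the free abelian group on $X_0,\dots,X_m$, the element $X_0$ is an integral linear combination of the elements $X_i-X_j-X_k$ with $(i,j,k)\in\mathcal T$.

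Fix a group $G$ with a finite generating set $S_0$. Let $\Omega=(G\sqcup\mathbb N)\times\mathbb N$. Define a weight $\lambda:\Omega\to\mathbb N$ by $\lambda(g,i)=|g|$ for $g\in G$, and $\lambda(r,i)=r$ for $r\in\mathbb N$. Every level set of $\lambda$ is countably infinite. Let $\Sigma$ be the group of all permutations of $\Omega$, and put
$$\nu(u)=\sup_{\omega\in\Omega}|\lambda(u\omega)-\lambda(\omega)|\in[0,\infty].$$
The function $\nu$ is symmetric and subadditive. Left translation on $G\times\mathbb N$ embeds $G$ in $\Sigma$, with $\nu(g)=|g|$.

A *framed set* is a countable $\Sigma$-set $Y$ together with an equivariant map $T$ from $Y$ to the finite subsets of $\Omega$ and an invariant function $k:Y\to\mathbb N$. We require that any $u\in\Sigma$ which fixes $T(y)$ pointwise also fixes $y$. The *weight* of $y$ is
$$\lambda_Y(y)=\max\big(\{k(y)\}\cup\lambda(T(y))\big).$$
Isomorphisms of framed sets preserve $T$ and $k$, hence weights. The *tautological orbit* is $\Omega$ with $T(\omega)=\{\omega\}$ and $k=0$.

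The orbit of $y$ is determined up to isomorphism by $T(y)$, $k(y)$ and the stabilizer of $y$. This stabilizer lies between the pointwise and setwise stabilizers of $T(y)$, so there are only countably many types of orbit. Call $Y$ *saturated* if each type occurs infinitely often. Saturated framed sets exist, any two are isomorphic, and a framed set containing a saturated one is saturated.

Call an endomorphism $\phi$ of $\Sigma$ *standard* if $\Omega$, with $\Sigma$ acting through $\phi$, has a saturated framing whose weight is $\lambda$.

**Lemma 1.1.2.** *Standard endomorphisms exist, and any two are conjugate by an element $a$ with $\nu(a)=0$. If $f$ is standard, then $f$ is injective, $\nu\circ f=\nu$, and $f^2$ is standard.*

*Proof.* A saturated $Y$ contains a tautological orbit, so every level set of $\lambda_Y$ is countably infinite. Transporting the action along a weight-preserving bijection $Y\to\Omega$ gives a standard endomorphism. An isomorphism between the framed sets of two standard endomorphisms is a weight-preserving permutation of $\Omega$ which conjugates one to the other.

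In any framed set $|\lambda_Y(uy)-\lambda_Y(y)|\le\nu(u)$, so $\nu(f(u))\le\nu(u)$. The tautological orbit gives the reverse inequality and injectivity.

If $(T,k)$ is a framing for $f$, then
$$T_2(y)=\bigcup_{\omega\in T(y)}T(\omega),\qquad k_2(y)=\max\big(\{k(y)\}\cup k(T(y))\big)$$
is a framing for $f^2$, again of weight $\lambda$. A tautological orbit for $f$ becomes, under $f^2$, a copy of the entire framed set of $f$. Hence the new framing is saturated. //

**Proposition 1.1.3.** *A standard endomorphism $f$ has a null system consisting of standard endomorphisms.*

*Proof.* Let $\mathcal A$ be the abelian group with a generator $[\phi]$ for each standard $\phi$, and a relation $[\phi]=[\phi']+[\phi'']$ whenever $\phi',\phi''$ have commuting images and pointwise product $\phi$. We show that $p[f]=0$ for every prime $p$. Taking $p=2,3$ gives $[f]=0$. This equation follows from finitely many of the relations, and these form a null system.

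Let $Y$ be saturated, and let $W$ be an $\mathbb F_p$-vector space of countably infinite dimension. Let $V$ be the space of finitely supported functions $\xi:Y\to W$. The actions of $\Sigma$ and $\operatorname{End}(W)$ on $V$ commute. Frame $V$ by
$$T(\xi)=\bigcup_{\xi(y)\ne0}T(y),\qquad k(\xi)=\max_{\xi(y)\neq0}k(y),$$
an empty maximum being $0$.

Each non-zero idempotent $e\in\operatorname{End}(W)$ defines another action and framing on $V$:
$$\phi_e(u)\xi=u(e\xi)+(1-e)\xi,\qquad T_e(\xi)=T(e\xi),\qquad k_e(\xi)=\max\{k(e\xi),\lambda_V((1-e)\xi)\}.$$
The new weight is $\max\{\lambda_V(e\xi),\lambda_V((1-e)\xi)\}=\lambda_V(\xi)$, independently of $e$. The new framing is saturated, because the functions supported at one point with a fixed non-zero value in $eW$ form a copy of $Y$.

Choose pairwise orthogonal idempotents $e_1,e_2,e_3$ of infinite rank. Identify $V$ with $\Omega$ by an isomorphism of framed sets which carries $\phi_{e_1}$ to $f$. Then every $\phi_e$ is standard. Put $\mu(e)=[\phi_e]$. If $ee'=e'e=0$, then $\phi_e$ and $\phi_{e'}$ have commuting images and product $\phi_{e+e'}$, so $\mu(e+e')=\mu(e)+\mu(e')$.

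The $e_i$ are the diagonal matrix units of a (possibly non-unital) copy of $M_3(\mathbb F_p)$ in $\operatorname{End}(W)$. For $v\in\mathbb F_p^3$ and a linear form $\ell$ with $\ell(v)=1$, write $\mu(v,\ell)$ for the value of $\mu$ at the idempotent $v\otimes\ell$. Suppose $\ell(v)=\ell'(v')=1$ and $\ell(v')=\ell'(v)=0$. Then both sides of
$$v\otimes\ell+v'\otimes\ell'=(v+v')\otimes\ell+v'\otimes(\ell'-\ell)$$
are sums of two orthogonal idempotents. Therefore
$$\mu(v+v',\ell)-\mu(v,\ell)=\mu(v',\ell')-\mu(v',\ell'-\ell).\tag{1.1.4}$$

Fix $\ell$ and $0\ne v'\in\ker\ell$, and denote the left side by $d(v)$. Given $v''\in\ker\ell$ independent of $v'$, choose $\ell'$ to vanish on both $v$ and $v''$. Then (1.1.4) shows $d(v+v'')=d(v)$. Applying this to $v''$ and then to $v'-v''$ gives $d(v+v')=d(v)$. Hence
$$p\,d(v)=\sum_{i=0}^{p-1}d(v+iv')=0,$$
since the sum telescopes. So $p\mu(v,\ell)$ does not depend on $v$. By transposition it does not depend on $\ell$ either. With $v_i,\ell_i$ the standard dual bases, we obtain
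$$p\mu(e_1)=p\mu(v_1,\ell_1+\ell_2)=p\mu(v_2,\ell_1+\ell_2)=p\mu(e_2).$$

Now write $e_1=e'+e''$ with $e',e''$ orthogonal idempotents of infinite rank. The same argument applies to $(e',e_2,e_3)$ and to $(e'',e_2,e_3)$. Thus $p\mu(e')=p\mu(e'')=p\mu(e_1)$, and additivity forces $p\mu(e_1)=0$. //

### 1.2 The group $\Gamma$

**Proposition 1.2.1.** *There are a finitely generated group $U\supset G$, an injective endomorphism $f$ of $U$, and an element $x\in U$ such that*

*a) $f^2(u)=xf(u)x^{-1}$ for all $u\in U$;*

*b) $f$ has a null system of endomorphisms of $U$.*

*Moreover $G$ embeds isometrically in $\Gamma=\langle U,t\mid tut^{-1}=f(u)\rangle$, and $\Gamma$ is finitely presented if $G$ is.*

*Proof.* By section 1.1 there are a standard endomorphism $f_\Sigma$ and elements $x,a_0=1,a_1,\dots,a_m$ of $\Sigma$, all with $\nu=0$, with two properties. First, $f_\Sigma^2=xf_\Sigma x^{-1}$. Second, the conjugates $a_if_\Sigma a_i^{-1}$ form a null system, with triples $\mathcal T$.

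Regard $S=S_0\sqcup\{x,a_1,\dots,a_m\}$ as a set of letters. Let $E$ be the free group on $S$ and a disjoint copy $S'$. Define endomorphisms of $E$ by
$$f(s)=s',\qquad f(s')=xs'x^{-1},\qquad \phi_i=a_ifa_i^{-1}.$$
Let $R$ consist of a set of defining relators of $G$ together with the words
$$f^2(y)^{-1}xf(y)x^{-1},\qquad[\phi_j(y),\phi_k(y')],\qquad\phi_i(y)^{-1}\phi_j(y)\phi_k(y),$$
where $y,y'\in S\sqcup S'$ and $(i,j,k)\in\mathcal T$. Put $U_0=\langle S,S'\mid R,f(R)\rangle$.

The homomorphisms $f^2$ and $xfx^{-1}$ from $E$ to $U_0$ agree on generators, hence everywhere. So $f^2(R)$ is trivial in $U_0$, and $f$ descends to $U_0$. Properties a) and b) hold there because they hold on generators.

Let $U=U_0/\bigcup_k\ker f^k$. Then $f$ induces an injective endomorphism of $U$, and a) and b) persist. Since $\bigcup_k\ker f^k$ is killed by the relations $tut^{-1}=f(u)$, we have
$$\Gamma=\langle S,S',t\mid R,\ f(R),\ tyt^{-1}=f(y)\ (y\in S\sqcup S')\rangle .$$
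This presentation is finite if that of $G$ is.

Map $E$ to $\Sigma$ by $s\mapsto s$ and $s'\mapsto f_\Sigma(s)$. This map intertwines $f$ with $f_\Sigma$ and kills $R$. As $f_\Sigma$ is injective, it factors through $U$. Hence $G$ embeds in $U$, and so in $\Gamma$.

Give $\Gamma$ the generating set $S\cup\{t\}$. Suppose a word of length $l$ represents $g\in G$. Its exponent sum in $t$ is zero. Conjugating by $t^l$ therefore expresses $f^l(g)$ as a product of at most $l$ elements $f^{k}(s)^{\pm1}$, with $k\ge0$ and $s\in S$. Applying $\nu$ to the images in $\Sigma$ gives $|g|_G=\nu(f_\Sigma^l(g))\le l$. //

Put $H=f(U)$. Then $\Gamma$ is also the ascending HNN extension of $H$ with stable letter $t$. By a), the elements $x$ and $t$ conjugate $H$ in the same way. So there is a homomorphism
$$\rho:\Gamma\to U,\qquad \rho|_H=\mathrm{id},\quad\rho(t)=x.$$
The endomorphisms $\psi_i=\phi_i\circ\rho$ of $\Gamma$ form a null system for $\psi_0=t\rho t^{-1}$.

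## 2. Higher Dehn functions

### 2.1 Chains of bounded mesh

Let $C_*$ be the homogeneous bar resolution of $\mathbb Z$ over $\Gamma$. Thus $C_n$ is the free abelian group on the simplices $\sigma=(g_0,\dots,g_n)$, with the $\ell^1$-norm. Write $|\sigma|=1+\operatorname{diam}\sigma$. The *mesh* of a chain is the largest diameter of its simplices. Let $B(D)$ be the ball of radius $D$ about $1$.

For chains $a,b$, let $a\cdot b$ be the image of their shuffle product under multiplication $\Gamma\times\Gamma\to\Gamma$. If $a\in C_p$ and $b\in C_q$, then
$$\partial(a\cdot b)=\partial a\cdot b+(-1)^pa\cdot\partial b,\qquad\|a\cdot b\|\le\tbinom{p+q}{p}\|a\|\,\|b\|.$$
If $a$ and $b$ lie in commuting subgroups, the mesh of $a\cdot b$ is at most the sum of their meshes.

The letter $K$ denotes constants which may change from line to line. They depend only on $\Gamma$, the degree, equivariant maps fixed in advance, and a bound for the mesh of the given cycles. We say that $z\sim z'$ *at cost $M$* if $z-z'$ bounds a chain of mesh at most $K$ and norm at most $KM$. This relation is preserved by left translations and by fixed endomorphisms.

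**Lemma 2.1.1.** *Let $\psi$ be an endomorphism of $\Gamma$. Let $\Theta,\Theta':C_{\le n}\to C_*$ be augmentation-preserving chain maps which are $\psi$-equivariant. Then $\Theta z\sim\Theta'z$ at cost $\|z\|$ for every $n$-cycle $z$ of bounded mesh.*

*Proof.* The source is free and the target is acyclic, so there is a $\psi$-equivariant chain homotopy. There are finitely many orbits of simplices of bounded diameter. The values of the homotopy on such simplices therefore have bounded norm and bounded mesh. //

We will use this finiteness of orbits for other equivariant maps as well.

### 2.2 Compressing a cycle

Thompson's group is
$$F=\langle x_0,x_1\mid[x_0x_1^{-1},x_2],\ [x_0x_1^{-1},x_3]\rangle,\qquad x_{k+1}=x_0^{-k}x_1x_0^k.$$
The shift $\mathrm{sh}:x_k\mapsto x_{k+1}$ is an isomorphism of $F$ onto $F_1=\langle x_1,x_2\rangle$. The group $F$ is the ascending HNN extension of $F_1$ with relations $x_0^{-1}yx_0=\mathrm{sh}(y)$ [BG]. Guba proved that the Dehn function of $F$ is quadratic [Gu].

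In $\Gamma$ the element $x^{-1}t$ centralizes $H$. Its conjugates $t^{-k}(x^{-1}t)t^k$, for $k\ge1$, therefore centralize $U$, and in particular $x$. So $x_0\mapsto t$, $x_1\mapsto x^{-1}t$ defines a homomorphism $F\to\Gamma$, under which $F_1$ centralizes $H$.

We accordingly write $t=x_0$ and $x=x_0x_1^{-1}$ in $F$ as well. Put $c_j=t^{-j}x^j$. Since $c_j=t^{-1}c_{j-1}t\,x_1^{-1}$, induction gives
$$c_j=\mathrm{sh}(c_{j-1})\,x_1^{-1}\in F_1\qquad(j\ge1).\tag{2.2.1}$$
Define edges $e=(1,t^{-1})$ and $e_j=(c_j,t^{-1}c_{j-1})=c_j\,(1,x^{-1})$.

**Lemma 2.2.2.** *For each $m\ge1$ there are 1-chains $\gamma_0,\dots,\gamma_m$ with vertices in $F_1$, and 2-chains $\beta_1,\dots,\beta_m$ with vertices in $F_1\cup t^{-1}F_1$, all of mesh at most $K$, such that*
$$\partial\gamma_j=c_j-1,\qquad\partial\beta_j=e-e_j+t^{-1}\gamma_{j-1}-\gamma_j,\qquad\sum_j\|\gamma_j\|+\sum_j\|\beta_j\|\le Km^2 .$$

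*Proof.* The element $c_{m-1}$ has length at most $3m$ in $F$. By (2.2.1) there is thus an edge path $\gamma$ in $F_1$ from $1$ to $c_m$ of length at most $Km$. Consider the loop
$$\ell=\sum_{j=1}^mt^j(e-e_j)-t^m\gamma .$$

Present $F$ as an HNN extension of the finitely presented group $F_1$, with $x=tx_1^{-1}$ as an additional generator. The vertices of each 2-cell lie in one coset of $F_1$, or in two cosets adjacent in the Bass–Serre tree. Triangulate a van Kampen diagram given by Guba's theorem. This yields a chain $\beta$ of bounded mesh with $\partial\beta=\ell$ and $\|\beta\|\le Km^2$, whose simplices have the same property.

The cosets $t^jF_1$, $j\in\mathbb Z$, form a line in the tree. Call $t^jF_1$ *level $j$*. We first move $\beta$ onto this line. For each $j$, let $t^j\beta'$ be the part of $\beta$ made of simplices with a vertex in a branch leaving the line at level $j$. Since $\ell$ lies over the line, $\ell'=\partial\beta'$ is a cycle in $F_1$. Replace $\beta'$ by
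$$t\,\mathrm{sh}(\beta')+\ell'\cdot(1,t).$$
As $t\,\mathrm{sh}(y)=yt$ for $y\in F_1$, this chain also has boundary $\ell'$. It has bounded mesh and norm at most $K\|\beta'\|$, and its vertices lie in $F_1\cup tF_1$. So we may assume that each simplex of $\beta$ lies within two consecutive levels.

Let $t^j\beta_j$ be the part of $\beta$ whose highest level is $j$. For $0\le j\le m$ define
$$t^j\gamma_j=\sum_{i=1}^jt^i(e-e_i)-\partial\sum_{i\le j}t^i\beta_i .$$
This chain lies in levels $\le j$. Using $\partial\beta=\ell$, it can be rewritten as a chain in levels $\ge j$. Hence $\gamma_j$ lies in $F_1$. The only terms of the definition lying wholly in level $j$ come from $\partial(t^j\beta_j)$, so $\|\gamma_j\|\le3\|\beta_j\|$. The two boundary formulas follow from the definition. //

**Proposition 2.2.3.** *Let $n\ge1$ and $D\ge1$. Let $z\in C_n$ be a cycle of bounded mesh with vertices in $B(D)$. Then for some $g\in\Gamma$ we have $z\sim g\,\psi_0(z)$ at cost $D\|z\|$.*

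*Proof.* Let $L_*\subset C_*$ be spanned by the simplices contained in a single left coset of $H$. It is a free resolution of $\mathbb Z[\Gamma/H]$, and it is preserved by right multiplication by $t^{-1}$. The Bass–Serre tree gives an exact sequence
$$0\to\mathbb Z[\Gamma/H]\to\mathbb Z[\Gamma/H]\to\mathbb Z\to0,\qquad gH\mapsto gt^{-1}H-gH .$$
Hence the mapping cone $M_n=L_n\oplus L_{n-1}$, with differential
$$\partial(a,b)=\big(\partial a+(-1)^{n-1}(bt^{-1}-b),\ \partial b\big),$$
is a free resolution of $\mathbb Z$.

The formula $(a,b)\mapsto a+b\cdot e$ is an equivariant chain map $M_*\to C_*$. Choose an equivariant augmentation-preserving chain map in the other direction, and let $(a,b)$ be the image of $z$. By Lemma 2.1.1,
$$z\sim z_1:=a+b\cdot e\quad\text{at cost }\|z\|.$$
The chains $a,b$ have bounded mesh and norm at most $K\|z\|$. All vertices of $a$, $b$ and $z_1$ lie in $B(D')$ for some integer $1\le D'\le KD$.

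Let $\chi:\Gamma\to\mathbb Z$ be the exponent sum in $t$. For $D'<N\le2D'$, let $a_j,b_j$ be the parts of $a,b$ on which $\chi=j-N$. They vanish unless $1\le j\le3D'$, and they satisfy
$$\partial b_j=0,\qquad\partial a_j=(-1)^n(b_{j+1}t^{-1}-b_j).$$
Apply Lemma 2.2.2 with $m=3D'$, map the resulting chains to $\Gamma$, and put
$$w=\sum_j(a_j\cdot\gamma_j+b_j\cdot\beta_j).$$
In $\partial w$ the terms $b_j\cdot(t^{-1}\gamma_{j-1}-\gamma_j)$ cancel, leaving
$$(-1)^n\partial w=z_2-z_1,\qquad z_2=\sum_j(a_jc_j+b_j\cdot e_j).$$

For $h\in H$ and $y\in F_1\cup t^{-1}F_1$, the conjugate $y^{-1}hy$ is $h$ or $tht^{-1}$. So $w$ has mesh at most $K$. Averaged over the $D'$ choices of $N$, its norm is at most
$$K(\|a\|+\|b\|)\,m^2/D'\le KD\|z\|.$$
Fix an $N$ for which this bound holds.

The cycle $z_2$ is the image of $z_1$ under the map $g\mapsto gc_j$, where $j=\chi(g)+N$. For $g\in B(D')$ we have $t^Ngt^{-j}\in H$, because $N>D'$. Therefore
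$$gc_j=t^{-N}\rho(t^Ngt^{-j})\,x^j=c_N\,\rho(g).$$
So $z_2=c_N\rho(z_1)\sim c_N\rho(z)$ at cost $\|z\|$. Finally, Lemma 2.1.1 gives $\rho(z)\sim\rho(z)t^{-1}=t^{-1}\psi_0(z)$ at cost $\|z\|$. //

### 2.3 Filling a compressed cycle

We will prove the following statement by induction on $n\ge1$.

**$(E_n)$** *There is an exact sequence $P_n\to\dots\to P_0=\mathbb Z[\Gamma]\to\mathbb Z\to0$, with each $P_k$ finitely generated and free, in which $\operatorname{Fill}(z)\le\kappa_k\|z\|^{1+1/k}$ for all $k$-cycles with $1\le k<n$.*

The Cayley graph gives $(E_1)$. Assume $(E_n)$ from here to the end of section 2.4.

Choose an equivariant chain map $\iota:P_*\to C_*$ which is the identity in degree $0$. Define an equivariant chain map $\tau:C_{\le n}\to P_*$, also the identity in degree $0$, by taking $\tau\sigma$ to be a filling of $\tau\partial\sigma$ of least norm. Induction on $k$ gives
$$\|\tau\sigma\|\le K|\sigma|^k\qquad(\sigma\text{ a }k\text{-simplex},\ k\le n).\tag{2.3.1}$$
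For an $(n+1)$-simplex $\sigma$, put $z_\sigma=\tau\partial\sigma$. This is a cycle in $P_n$ with $\|z_\sigma\|\le K|\sigma|^n$.

**Proposition 2.3.2.** *Let $z\in C_n$ be a cycle of mesh at most $r$. Suppose $z=\partial\sum m_\sigma\sigma$, where the simplices $\sigma$ have vertices in $B(D)$ and $D\ge1$. For each $\sigma$ let $M_\sigma$ be either $D|\sigma|^n$, or the norm of some chain of mesh at most $r$ with boundary $\iota z_\sigma$. Then $z\sim0$ at cost*
$$D\|z\|+\sum_\sigma|m_\sigma|\big(|\sigma|^{n+1}+M_\sigma\big).\tag{2.3.3}$$

*Proof.* Write $\bar\tau=\iota\tau$. All its values have mesh at most $K$. Fix $(i,j,k)\in\mathcal T$, and for $q\le n$ define
$$\Theta(g_0,\dots,g_q)=\sum_{p=0}^q\psi_j\bar\tau(g_0,\dots,g_p)\cdot\psi_k\bar\tau(g_p,\dots,g_q).$$
This is a chain map, being built from the Alexander–Whitney diagonal. It is $\psi_i$-equivariant, because $\psi_j$ and $\psi_k$ have commuting images and product $\psi_i$. By Lemma 2.1.1,
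$$\psi_iz\sim\Theta z,\qquad\psi_jz\sim\psi_j\bar\tau z,\qquad\psi_kz\sim\psi_k\bar\tau z$$
at cost $\|z\|$. Also $\bar\tau z=\sum m_\sigma\iota z_\sigma$.

For $\sigma=(g_0,\dots,g_{n+1})$ we can still form the middle terms of the same expression:
$$\Theta'\sigma=\sum_{p=1}^n\psi_j\bar\tau(g_0,\dots,g_p)\cdot\psi_k\bar\tau(g_p,\dots,g_{n+1}).$$
This chain has bounded mesh, and by (2.3.1) its norm is at most $K|\sigma|^{n+1}$. The omitted terms of the diagonal are $g_0\otimes\sigma$ and $\sigma\otimes g_{n+1}$. Hence
$$\Theta\partial\sigma=\partial\Theta'\sigma+\psi_j(g_0)\,\psi_k(\iota z_\sigma)+\psi_k(g_{n+1})\,\psi_j(\iota z_\sigma).$$
It follows that, at cost $\|z\|+\sum|m_\sigma||\sigma|^{n+1}$,
$$\psi_iz-\psi_jz-\psi_kz\sim\sum_\sigma m_\sigma\Big[(\psi_j(g_0)-1)\,\psi_k(\iota z_\sigma)+(\psi_k(g_{n+1})-1)\,\psi_j(\iota z_\sigma)\Big].$$

Each bracket is $\sim0$ at cost $M_\sigma$. This is immediate if $M_\sigma$ is the norm of a filling of $\iota z_\sigma$. Otherwise let $\gamma$ be a geodesic edge path from $1$ to $g_0$. The first term in the bracket bounds $\psi_j(\gamma)\cdot\psi_k(\iota z_\sigma)$, which has bounded mesh and norm at most $KD|\sigma|^n$. The second term is treated in the same way.

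Thus $\psi_iz-\psi_jz-\psi_kz\sim0$ at cost (2.3.3), for every triple in $\mathcal T$. By Definition 1.1.1 ii), $\psi_0z\sim0$ at that cost. Proposition 2.2.3 completes the proof. //

**Corollary 2.3.4.** *The module of cycles in $P_n$ is finitely generated.*

*Proof.* Let $z\in P_n$ be a cycle. Then $\iota z$ is a boundary in $C_*$, and its mesh is bounded independently of $z$. By Proposition 2.3.2, with $M_\sigma=D|\sigma|^n$, it bounds a chain of mesh at most $K$. So $\tau\iota z$ lies in the submodule generated by the $z_\sigma$ with $\operatorname{diam}\sigma\le K$. These form finitely many orbits.

Let $h$ be an equivariant homotopy with $\partial h+h\partial=1-\tau\iota$ in degrees below $n$. The map $1-\tau\iota-h\partial$ sends $P_n$ into the cycles. Its image is finitely generated and contains $z-\tau\iota z$. //

We can therefore extend the resolution by a finitely generated free module $P_{n+1}$. Extend $\iota$, $\tau$ and $h$ by one degree. Finiteness of orbits gives, for cycles $z\in P_n$,
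$$\iota z\sim0\text{ at cost }M\quad\Longrightarrow\quad\operatorname{Fill}(z)\le K(M+\|z\|).\tag{2.3.5}$$

### 2.4 The Euclidean inequality

If $p$ is a module basis element of $P_k$, we say that $gp$ is *located* at $g$. Put $\alpha=1+1/n$. A cycle $z\in P_n$ is *reducible* if $z=z'+z''$, where $z'$ and $z''$ are cycles of strictly smaller norm and
$$\|z'\|^\alpha+\|z''\|^\alpha\le\|z\|^\alpha.$$

**Lemma 2.4.1.** *Let $z\in P_n$ be a non-zero irreducible cycle. Let $Z$ be the set of locations of its terms, and let $D=\|z\|^{1/n}$. Then $\operatorname{diam}Z\le KD$, and for $1\le s\le D$ every $s$-separated subset of $Z$ has at most $K(D/s)^n$ points.*

*Proof.* Choose $r\ge1$ so that the boundary of a basis element of $P_n$ located at $g$ is located within distance $r$ of $g$. Fix $g\in Z$. Let $z_k$ be the part of $z$ located within distance $2rk$ of $g$, and put $V_k=\|z_k\|\ge1$. The chains $\partial z_k$ and $\partial(z-z_{k+1})$ have disjoint locations, so
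$$\|\partial z_k\|\le K(V_{k+1}-V_k).$$

Suppose $V_k\le3^{-n-1}\|z\|$, and suppose $\partial z_k=\partial y$ with $\|y\|\le V_k/2$. Then $z$ is the sum of the cycles $z_k-y$ and $z-z_k+y$, both of smaller norm, and
$$\big(\tfrac32V_k\big)^\alpha+\big(\|z\|-\tfrac12V_k\big)^\alpha\le\tfrac32V_k\cdot\tfrac D3+\big(\|z\|-\tfrac12V_k\big)D=\|z\|^\alpha .$$
This contradicts irreducibility. Hence, as long as $V_k\le3^{-n-1}\|z\|$, we have
$$V_{k+1}-V_k\ge V_k^{1-1/n}/K .$$
For $n\ge2$ this follows from $(E_n)$ applied to $\partial z_k$. For $n=1$ it follows from $\partial z_k\ne0$.

In this range $V_k^{1/n}$ increases by at least $1/K$ at each step. So
$$V_k\ge\min\{D,k+1\}^n/K\quad\text{for all }k.$$
For $s\le D$, the open ball of radius $s/2$ about a point of $Z$ therefore carries norm at least $s^n/K$. This bounds the size of an $s$-separated set.

Finally, any two points of $Z$ are joined in $Z$ by steps of length at most $2r$. Otherwise $z$ would split into two non-zero cycles with disjoint supports, and would be reducible. Since $Z$ is covered by $K$ balls of radius $D$, its diameter is at most $KD$. //

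**Theorem 2.4.2.** *The statement $(E_{n+1})$ holds.*

*Proof.* We show $\operatorname{Fill}(z)\le\kappa\|z\|^\alpha$ by induction on $\|z\|$. The constant $\kappa$ and an auxiliary $\varepsilon\in(0,1)$ are chosen at the end. None of the constants $K$ depends on them.

The zero cycle and the reducible cycles are immediate. Let $z$ be non-zero and irreducible, put $D=\|z\|^{1/n}$, and translate so that $1\in Z$. The cycle $\iota z$ has bounded mesh and norm at most $KD^n$. Its vertices are within distance $K$ of $Z$. By Lemma 2.4.1, Theorem A.1 of the appendix applies to $\iota z$ and the union of $Z$ with these vertices. It gives
$$\iota z=\partial\sum m_\sigma\sigma,\qquad\sum|m_\sigma|\,|\sigma|^{n+1/2}\le KD^{n+1/2},$$
with all vertices in $B(KD)$. In particular $\sum|m_\sigma||\sigma|^{n+1}\le KD^{n+1}$.

We apply Proposition 2.3.2, choosing $M_\sigma$ according to the size of $\sigma$.

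If $|\sigma|>\varepsilon D$, use the first alternative. Then
$$M_\sigma\le KD|\sigma|^n\le K\varepsilon^{-1/2}D^{1/2}|\sigma|^{n+1/2}.$$

If $|\sigma|\le\varepsilon D$, then $\|z_\sigma\|\le K\varepsilon^n\|z\|<\|z\|$, provided $\varepsilon$ is small. Use the image under $\iota$ of a least filling of $z_\sigma$. By the induction hypothesis,
$$M_\sigma\le K\kappa|\sigma|^{n+1}\le K\kappa\,\varepsilon^{1/2}D^{1/2}|\sigma|^{n+1/2}.$$

Summing and using (2.3.5), we obtain
$$\operatorname{Fill}(z)\le K_0\big(\varepsilon^{-1/2}+\kappa\,\varepsilon^{1/2}\big)D^{n+1},$$
where $K_0$ is independent of $z$, $\kappa$ and $\varepsilon$. Fix $\varepsilon$ small enough that also $K_0\varepsilon^{1/2}\le1/2$, and put $\kappa=2K_0\varepsilon^{-1/2}$. The right side is then at most $\kappa D^{n+1}=\kappa\|z\|^\alpha$. //

*Proof of Theorem A.* The induction builds a resolution $P_*$ of finite type satisfying i). Equivariant comparison maps transfer the inequalities to any other free resolution of finite type. Statement ii) is part of Proposition 1.2.1.

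If $G$ is finitely presented, so is $\Gamma$. A finitely presented group of type $FP_\infty$ is of type $F_\infty$ [Br, VIII.7]. For groups of type $F_\infty$ one has $\delta^n\preceq FV^{n+1}$ for all $n\ge2$ (see [Y1] or [ABDY]). This gives iii). //

### 2.5 Cohomology and other consequences

*Proof of Theorem B.* The maps $\iota$ and $\tau$ are now defined in every degree, and (2.3.1) holds for all $k$.

We first check that $\tau\sigma$ is located within a distance of $\sigma$ which is polynomial in $|\sigma|$. Let $r$ be as in the proof of Lemma 2.4.1. Split the locations of $\tau\sigma$ into classes joined by steps of length at most $2r$. The corresponding parts of $\tau\sigma$ have disjointly located boundaries. By minimality none of these boundaries is zero, so each is a part of $\tau\partial\sigma$. Hence $\tau\sigma$ is located within distance $2r\|\tau\sigma\|+r$ of $\tau\partial\sigma$. The claim follows by induction on the degree.

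Define an equivariant homotopy between $1$ and $\iota\tau$ on $C_*$ by letting $h'\sigma$ be the cone from the first vertex of $\sigma$ over the cycle $\sigma-\iota\tau\sigma-h'\partial\sigma$. By induction, the norm of $h'\sigma$ and the distance of its vertices from $\sigma$ are polynomial in $|\sigma|$. So composition with $h'$ preserves cochains of polynomial growth.

Let $c\in\operatorname{Hom}_\Gamma(P_n,A)$. Its values on basis elements lie in finitely many orbits, so $c\circ\tau$ has polynomial growth. Thus $\iota^*$ and $\tau^*$ make the complex of polynomially bounded cochains homotopy equivalent to $\operatorname{Hom}_\Gamma(P_*,A)$. They do the same for the complex of all cochains, compatibly with the inclusion. So $\eta^*$ is an isomorphism.

If the action on $A$ is isometric, (2.3.1) gives $\|c(\tau\sigma)\|\le K|\sigma|^n$. //

The proof produces a polynomially bounded equivalence between the bar resolution and a resolution of finite type. It therefore applies equally to the p-semi-normed modules of [O].

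*Proof of Corollary C.* Higman constructed a finitely presented group containing every finitely generated recursively presented group [H]. Apply Theorems A and B to it. //

**Remark 2.5.1.** Suppose a group $\Gamma$ of type $FP_\infty$ contains an undistorted copy of $\mathbb Z^{n+1}$. The inclusion $\mathbb Z^{n+1}\subset\mathbb R^{n+1}$ extends, one coordinate at a time, to a Lipschitz map on $\Gamma$. The signed volume of the image of a simplex is then a non-equivariant cocycle on $C_{n+1}$, bounded on simplices of bounded diameter.

This cocycle takes the value $D^{n+1}$ on every filling of the triangulated boundary of a cube of side $D$. That boundary has norm at most $KD^n$. Hence $FV^{n+1}_\Gamma(v)\succeq v^{(n+1)/n}$, and the exponents of Theorem A are optimal.

Our construction gives no bound on $\delta^1_\Gamma$, even when $\delta^1_G$ is small. We leave the following open.

**Question 2.5.2.** If the word problem of $G$ is in NP, can $\Gamma$ be chosen finitely presented with $\delta^1_\Gamma$ polynomial as well?

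## Appendix. Subdivision of cycles at all scales

Chains, mesh and $|\sigma|$ are defined in any metric space as in section 2.1.

**Theorem A.1.** *Let $n\ge1$ and $r,Q,D\ge1$. Let $Z$ be a finite metric space of diameter at most $QD$. Assume that for each $1\le s\le D$, the space $Z$ lies within distance $Qs$ of a subset with at most $Q(D/s)^n$ points. Then every $n$-cycle $z$ in $Z$ with mesh at most $r$ and $\|z\|\le QD^n$ can be written*
$$z=\partial\sum m_\sigma\sigma,\qquad\sum|m_\sigma|\,|\sigma|^{n+1/2}\le KD^{n+1/2},$$
*where $K$ depends only on $n$, $r$ and $Q$.*

*Proof.* Choose $J$ with $2^{J-1}\le D<2^J$. We define independent random maps $\pi_0,\dots,\pi_J:Z\to Z$. The map $\pi_0$ is the identity and $\pi_J$ is constant. For $0<j<J$, let $Z_j$ be the subset provided for $s=2^j$. Attach to its points $q$ independent exponential random variables $\xi_q$ of mean $2^j$. Let $\pi_j(g)$ be the point $q\in Z_j$ maximizing $\xi_q-d(g,q)$. Ties have probability zero.

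We first show that, for $g_0,\dots,g_k$ at mutual distances at most $r$,
$$\mathbb P\big(\pi_jg_0,\dots,\pi_jg_k\text{ are distinct}\big)\le(2r\,2^{-j})^k.\tag{A.2}$$
This is trivial for $j=0$ and $j=J$. For the other $j$ we follow [MPVX]. Put $Y_q=\xi_q-d(g_0,q)$. If the images are distinct, the triangle inequality shows that the $k+1$ largest values of $Y_q$ lie within $2r$ of one another.

Condition on which $k$ indices give the largest values, and on all the remaining values. Let $y$ be the largest remaining value. The top $k$ variables are then independent, each conditioned only on exceeding $y$. For each of them, $Y_q-y$ is an exponential variable of mean $2^j$ plus a non-negative constant. So it is at most $2r$ with probability at most $2r\,2^{-j}$. This proves (A.2).

Next we bound displacements. For $0<j<J$, the probability that some $\xi_q$ with $q\in Z_j$ exceeds $2^j\log(4^{J-j}|Z_j|)$ is at most $4^{j-J}$. We also have $d(g,\pi_jg)\le Q2^j+\max_q\xi_q$ and $|Z_j|\le Q2^{n(J-j)}$. Hence, with probability at least $2/3$,
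$$d(g,\pi_jg)\le K\,2^j(J-j+1)\qquad\text{for all }g\in Z\text{ and }0\le j\le J.\tag{A.3}$$

Order $Z$ linearly. Let $o$ be the chain map which kills simplices with a repeated vertex, and sorts the others with the sign of the permutation. Coning from the first vertex gives a homotopy between $1$ and $o$ which has bounded norm and uses no new vertices. So $z-oz$ bounds a chain of mesh at most $r$ and norm at most $KD^n$. It remains to fill $oz$.

For $1\le j\le J$ consider the prism operator
$$\Pi_j(g_0,\dots,g_n)=\sum_{i=0}^n(-1)^i(\pi_{j-1}g_0,\dots,\pi_{j-1}g_i,\pi_jg_i,\dots,\pi_jg_n).$$
Since $\partial\Pi_jz=\pi_jz-\pi_{j-1}z$ and $o\pi_Jz=0$, we have
$$oz=-\partial\sum_{j=1}^Jo\Pi_jz .$$

By (A.2) and independence, the $i$-th term of a prism survives $o$ with probability at most $K2^{-ji}2^{-j(n-i)}$. Hence $\mathbb E\|o\Pi_jz\|\le KD^n2^{-jn}$. The random variable
$$X=\sum_{j=1}^J\|o\Pi_jz\|\,\big(2^j(J-j+1)\big)^{n+1/2}$$
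therefore satisfies
$$\mathbb EX\le KD^n\sum_{j=1}^J2^{j/2}(J-j+1)^{n+1/2}\le KD^{n+1/2}.$$

With probability at least $1/2$ we have $X\le2\,\mathbb EX$. Choose an outcome for which both this inequality and (A.3) hold. By (A.3), every simplex of $o\Pi_jz$ has $|\sigma|\le K2^j(J-j+1)$. The weighted norm of the filling is therefore at most $KX\le KD^{n+1/2}$. //
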